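\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\pg}{\mathrm{PG}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{Classification of pseudo-ovals in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
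We prove that, for each $n$ and all sufficiently large primes $p$, every pseudo-oval of order $p^n$ is a pseudo-conic. The proof uses character sums and the polynomial method to show that a pseudo-oval is algebraic, and then recovers a field of order $p^n$ from its second fundamental form. It follows that, for these primes, every translation generalized quadrangle of order $(p^n,p^n)$ is classical and every elation Laguerre plane of order $p^n$ is Miquelian.
\end{abstract}

\section{Introduction and motivation}

A \textit{pseudo-oval} of $\pg(3n-1,q)$ is a set of $q^n+1$ subspaces of dimension $n-1$, any three of which span the whole space. Its \textit{order} is $q^n$. Pseudo-ovals were introduced by Thas (\cite{Thas}). They are equivalent to translation generalized quadrangles of order $(q^n,q^n)$ (\cite[Section 8.7]{PT}) and to elation Laguerre planes (\cite{Steinke}), and they describe a class of additive MDS codes (\cite{BGL}). A recent survey is~\cite{HT}.

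Field reduction turns an oval of $\pg(2,q^n)$ into a pseudo-oval, which is called \textit{elementary}, or a \textit{pseudo-conic} if the oval is a conic. For $q$ odd these two notions agree, by Segre's theorem (\cite{Segre}). Whether any other pseudo-ovals exist is a long-standing problem. It is one half of the classification problem for translation generalized quadrangles, the other half being that of eggs. Non-elementary eggs do exist, and the known ones come from rank two commutative semifields. The classification results of~\cite{BLB} and~\cite{LR} apply to good eggs, for which a field of order $q^n$ is available from the start. The difficulty with an arbitrary pseudo-oval is that no such field is given.

In this paper we extend Segre's theorem to all pseudo-ovals of order $p^n$, where $n$ is arbitrary and the prime $p$ is large in terms of $n$. Earlier results need small order or an extra hypothesis. Casse, Thas and Wild (\cite{CTW}) showed that a pseudo-oval of odd order with a Desarguesian projection spread is a pseudo-conic. Shult and Thas settled the case of a pseudo-oval on a hyperbolic quadric of $\pg(5,q)$ (see~\cite[Theorem 7.8]{HT}), and the elliptic case is studied in~\cite{BMS}. For orders up to $64$ see~\cite{MPS}. Our proof gives no explicit bound on $p$, and it does not settle the remaining primes or the classification of eggs.

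Section~\ref{sec:prelim} fixes notation and quotes the results we need. In Section~\ref{sec:sums} we show that the affine sections of a pseudo-oval have many vanishing power sums. In Sections~\ref{sec:isolate} and~\ref{sec:dim} we deduce that they lie on $n$-dimensional varieties of bounded degree. In Section~\ref{sec:tangent} we identify the tangent spaces of these varieties with those of the pseudo-oval, and in Section~\ref{sec:field} we construct the field and obtain the classification, Theorem~\ref{thm:main}. Section~\ref{sec:impl} collects the consequences.

\section{Preliminaries}\label{sec:prelim}

We work over the prime field, which is no restriction, and use vector space dimensions. Let $p$ be odd, $s=p^n$ and $V=\F_p^{3n}$. Let $\cO=\{E_i: i\in I\}$ be a pseudo-oval of $V$ and put $X=\bigcup E_i$. The \textit{tangent space} $T_i$ is the unique $2n$-space which contains $E_i$ and meets every other $E_t$ trivially. We write $\pi_i:V\to V/T_i$ for the projection, and $M_{it}:E_t\to V/T_i$ for its restriction, which is bijective for $t\ne i$.

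\begin{theorem}[{\cite[8.7.2]{PT}}]\label{thm:dual}
The annihilators $T_i^\perp$ form a pseudo-oval of $V^*$ with tangent spaces $E_i^\perp$. Every vector outside $X$ lies in $0$ or $2$ of the $T_i$.
\end{theorem}

In particular three tangent spaces meet trivially, and the spaces $T_i\cap T_u$, $u\neq i$, together with $E_i$ form a spread of $T_i$.

We need two results on singularities. The first is applied to ideals by passing to general members.

\begin{theorem}[{\cite[1.5, 1.6]{Kawamata}}]\label{thm:centre}
Let $\fa$ be a nonzero ideal on a smooth variety in characteristic zero, and let $\beta$ be its log canonical threshold at a point of its zero set. Among the log canonical centres of $\fa^\beta$ through that point there is a unique minimal one, and it is normal there.
\end{theorem}

In characteristic $p$, let $J^{[p]}$ be the ideal generated by the $p$-th powers of the elements of $J$.

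\begin{theorem}[{\cite[Theorem 6.8]{HY}, \cite{MTW}}]\label{thm:HY}
Let $B$ be a finitely generated domain of characteristic zero, and let $0\ne\fa\subseteq J$ be proper ideals on a smooth affine $B$-scheme. Let $\beta$ be the least exponent for which, on the generic fibre, the multiplier ideal of $\fa^\beta$ lies in $J$. For a closed point of $\operatorname{Spec}B$ of characteristic $p$, let $\nu$ be the largest integer with $\fa^\nu\not\subseteq J^{[p]}$ on its fibre. Then for each $\eta>0$ we have $|\nu/p-\beta|<\eta$ at all closed points of a dense open set.
\end{theorem}

This is the comparison of test ideals with multiplier ideals, combined with the fact that the $F$-threshold of an ideal with $N$ generators lies between $\nu/p$ and $(\nu+N)/p$. If $J$ is prime, then $\beta$ is the log canonical threshold of $\fa$ at the generic point of the zero set of $J$.

Sections~\ref{sec:sums} and~\ref{sec:isolate} deal with one prime at a time. From Section~\ref{sec:dim} on we fix $n$, take a pseudo-oval of order $p^n$ for each $p$ in an infinite set of primes, and fix a non-principal ultrafilter on this set. Limits, the symbols $o$ and $O$, and the words ``for large $p$'' refer to the ultrafilter. It suffices to show that our pseudo-ovals are pseudo-conics for large $p$.

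The ultraproduct $F$ of the fields $\F_p$ has characteristic zero. A variety $Y$ over $F$ amounts to a sequence of varieties over $\F_p$ of bounded complexity, and by a subset of $Y$, or a function on $Y$, we mean a sequence of subsets of, or uniformly bounded functions on, the sets $Y(\F_p)$. We use the Lang--Weil estimate freely. A property holds for \textit{almost all} elements of a set if it fails for a proportion $o(1)$. A subset of positive density in a geometrically irreducible variety is Zariski dense. Real functions on $Y$, with the limit of the averaged inner product, complete to a Hilbert space $L^2(Y)$. A function is \textit{Frobenian} if, on a dense open set, it is a class function of the Frobenius element in a finite Galois cover. An example is the number of rational points in the fibres of a generically finite map.

\section{Character sums over affine sections}\label{sec:sums}

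Fix $i\in I$ and $0\ne x\in V/T_i$. Put $\cA=\pi_i^{-1}(x)$ and
\[
\Gamma=\Gamma_{i,x}=X\cap\cA=\{v_t : t\neq i\},\qquad v_t=M_{it}^{-1}x .
\]
Let $\psi(a)=\zeta^a$ with $\zeta=e^{2\pi \sqrt{-1}/p}$, let $\chi$ be the quadratic character of $\F_p$, and let $g=\sum\chi(a)\psi(a)$. For $c\in V^*$ put $\widehat\Gamma(c)=\sum_{v\in\Gamma}\psi(c(v))$.

The parity count below is a case of the antiregularity theorem of~\cite{BBW}; for the link with planar functions see also~\cite{SS}. The cyclotomic arguments are familiar from the theory of bent functions (\cite{KSW},~\cite{Hou}).

\begin{lemma}\label{lem:gauss}
If $u\ne i$ and $0\ne c\in T_u^\perp$, then $\widehat\Gamma(c)=\omega(c,x)g^n$ with $\omega(c,x)=\pm1$. Moreover $\omega(\lambda c,x)=\chi(\lambda)^n\omega(c,x)$ for $\lambda\in\F_p^*$.
\end{lemma}
\begin{proof}
On $\cA$ we have $1_\Gamma\equiv\sum_{j\ne i}1_{T_j}\pmod 2$. For $w\in T_i\setminus E_i$, the number of $v\in\Gamma$ with $v+w\in\Gamma$ is therefore congruent to the number of triples $(j,l,v)$ with $v\in\cA\cap T_j$ and $v+w\in T_l$. There are $s(s-1)$ such triples with $j\ne l$. Since $w$ lies in exactly one $T_j$ with $j\neq i$, there are $s$ with $j=l$. So each of the $s(s-1)$ vectors $w$ is a difference of two points of $\Gamma$, necessarily in just one way.

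Hence $|\widehat\Gamma(c)|^2=s$ when $c\notin E_i^\perp$, and $\widehat\Gamma(c)=0$ when $c\in E_i^\perp\setminus T_i^\perp$. As $p$ is totally ramified in $\mathbb{Z}[\zeta]$, Kronecker's theorem gives $\widehat\Gamma(c)=\pm\zeta^ag^n$ in the first case.

In the same way, the number of $v\in\Gamma$ with $\pi_uv=z$ is odd only for $z=0$. So $\widehat\Gamma(c)\equiv1\equiv g\pmod2$ for $c\in T_u^\perp$, which forces $\zeta^a=1$. The last statement follows by applying $\zeta\mapsto\zeta^\lambda$.
\end{proof}

For $z\in V/T_u$ define
\[
K_{iu}(x,z)=|\{v\in X:\pi_iv=x,\ \pi_uv=z\}|-1 .
\]
Then $K_{iu}(x,z)=K_{ui}(z,x)$, and Fourier inversion gives
\begin{equation}\label{eq:K}
K_{iu}(x,z)=\frac{g^n}{s}\sum_{0\ne c\in T_u^\perp}\omega(c,x)\psi(-c(z)).
\end{equation}

\begin{theorem}\label{thm:section}\leavevmode
\begin{enumerate}
\item[(a)] $\sum_{v\in\Gamma}P(v)=0$ for every polynomial $P$ over $\overline{\F}_p$ of degree less than $n(p-1)/2$.
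\item[(b)] For $\lambda\in\F_p\setminus\{0,1\}$, the map $(v,v')\mapsto\lambda v+(1-\lambda)v'$ is at most two-to-one on $\Gamma\times\Gamma$.
\item[(c)] For $z\ne0$ and $\sigma\in\F_p^*$ we have $K_{iu}(x,\sigma^2z)=K_{iu}(x,z)=\pm1$.
\end{enumerate}
\end{theorem}
\begin{proof}
(a) Every $\widehat\Gamma(c)$ is divisible by $(\zeta-1)^{n(p-1)/2}$. For linear forms $c_1,\dots,c_d$, the same is then true of $\sum_{v\in\Gamma}\prod_j(\psi(c_j(v))-1)$. This sum is congruent to $(\zeta-1)^d\sum_v\prod_jc_j(v)$ modulo $(\zeta-1)^{d+1}$.

(b) Let $r(w)$ be the size of the fibre over $w\in\cA$, and put $\varepsilon=\sum_{u\ne i}1_{T_u}-1$ on $\cA$. Modulo $T_i^\perp$, each linear form lies in $E_i^\perp$ or in some $T_u^\perp\setminus\{0\}$. The Fourier transforms of $r-1$ and $\varepsilon$ vanish in the first case, and equal $\chi(\lambda(\lambda-1))^ns$ and $s$ in the second. So $r=1\pm\varepsilon\le2$.

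(c) The invariance follows from~\eqref{eq:K}. The $s-1$ values with $z\ne0$ are odd, and by Parseval their squares add up to $s-1$.
\end{proof}

\section{Isolating an algebraic piece}\label{sec:isolate}

We show that any subset of $\F_p^N$ can be cut down, by a polynomial of small degree, to a dense subset of a variety of bounded degree. Polynomials in this section have coefficients in $\overline{\F}_p$. The induction is in the spirit of~\cite{Walsh}, the Frobenius roots are those of~\cite{BlMS}, and the first lemma uses the determinant of St\"ohr and Voloch (\cite{SV}). Recall that an affine variety of dimension $k$ and degree $d$ has at most $dp^k$ rational points.

\begin{lemma}\label{lem:curve}
Given $N$ and $c>0$ there are $\eta>0$ and $D$ with the following property for large $p$. Let $P_1,\dots,P_{N-1}$ have degree at most $\eta p$, and let $C$ be a component of their zero set in $\A^N$. If $C$ has at least $cp\deg C$ rational points at which the $dP_j$ are independent, then $\deg C\le D$.
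\end{lemma}
\begin{proof}
Let $K$ be the function field of $C$, and let $\xi$ be the derivation sending $Q$ to the Jacobian determinant of $P_1,\dots,P_{N-1},Q$. We may assume $\xi x_1\ne0$ in $K$. Choose $e$ so that $m=\binom{e+2}2$ satisfies $c(m-1)>2e$. Fix $l>1$, let $\phi$ be the vector of the $m$ monomials of degree at most $e$ in $x_1,x_l$, and put
\[
W=\det(\phi^p,\phi,\xi\phi,\dots,\xi^{m-2}\phi),
\]
where $\phi^p$ is taken entrywise. For $\eta$ small, $\deg W\le2ep$. At one of the given points, with local parameter $y$, the derivation $\xi$ is a unit times $d/dy$, and
\[
\phi^p\equiv\phi(0)\equiv\sum_{j\le m-2}\frac{(-y)^j}{j!}\frac{d^j\phi}{dy^j}\pmod{y^{m-1}}.
\]
So $W$ vanishes there to order $m-1$, and $W=0$ on $C$ by B\'ezout's theorem.

If $\phi,\xi\phi,\dots,\xi^{m-1}\phi$ were independent over $K$, then $\phi^p$ would be a nonzero combination of the first $m-1$ of them, and applying $\xi$ would give a dependence. So the Wronskian vanishes, and the entries of $\phi$ are dependent over $\ker\xi=K^p$.

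Thus each $x_l$ satisfies a relation of degree at most $e$ with $x_1$ over $K^p$. The generic point of $C$ is a point of degree $p$ over $K^p$, and it lies on an irreducible curve $C'$ over $K^p$ of degree at most $e^{N-1}$. If $\eta e^{N-1}<1$, B\'ezout's theorem shows that every $P_j$ vanishes on $C'$. Hence $C'$ is the base change of $C$.
\end{proof}

For a set $S$ and a polynomial $G$ put $S_G=\{a\in S:G(a)\ne0\}$.

\begin{theorem}\label{thm:isolate}
Given $N$ and $\epsilon>0$ there is a constant $C$ with the following property. If $p>C$ and $\emptyset\ne S\subseteq\F_p^N$, then there are a polynomial $G$ of degree at most $\epsilon p$ and an irreducible variety $Y$ of degree at most $C$ such that $S_G\subseteq Y$ and $|S_G|\ge p^{\dim Y}/C$.
\end{theorem}
\begin{proof}
We use the following remark twice. If $b$ is a simple common zero of $P_1,\dots,P_N$ and $P_j=\sum_l a_{jl}(x_l-b_l)$, then $\det(a_{jl})$ is nonzero at $b$ and vanishes at the other common zeros. Its degree can be taken at most $\sum\deg P_j$.

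Choose $\epsilon\gg\epsilon_N\gg\dots\gg\epsilon_0>0$, each small enough in terms of $N$ and the previous one. Let $r$ be maximal such that there are $G,P_1,\dots,P_r$ of degree at most $\epsilon_rp$ for which $S_G\neq\emptyset$ and, at each point of $S_G$, the $P_j$ vanish and have independent differentials. If $r=N$, the remark isolates a point and we are done. Otherwise put $k=N-r$ and $\delta=\epsilon_{r+1}/4N$. Let $\cY$ be the union of those components of the zero set of the $P_j$ which meet $S_G$. It is smooth of dimension $k$ along $S_G$.

\medskip\noindent\textit{Step 1: a polynomial $Q$ of degree at most $\delta p$ which vanishes on $S_G$ vanishes on $\cY$.}
Suppose not. Let $j$ be the least order of vanishing of $Q|_\cY$ at a point of $S_G$, attained at $a$. Take a power $q>j$ of $p$, put $e=\lceil kq/j\rceil$, and write
\[
H=(P_1\cdots P_r)^{q-1}Q^e=\sum_{0\le\alpha_l<q}x^\alpha H_\alpha^q .
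\]
For any ideal $\fa$ we have $H\in\fa^{[q]}$ if and only if all $H_\alpha\in\fa$. Use local coordinates which include the $P_l$. Since $ej\ge kq$, we have $H\in\fm_b^{[q]}$ for all $b\in S_G$. Since $ej<(k+1)q$, we have $H\notin((P_1,\dots,P_r)+\fm_a^{k+1})^{[q]}$. So some $H_\alpha$ vanishes on $S_G$ and has order at most $k$ along $\cY$ at $a$. Its degree is at most $(N\epsilon_r+(N+1)\delta)p$.

The maximal minors of the Jacobian of $(P_1,\dots,P_r,\,\cdot\,)$ are derivations which span the tangent space of $\cY$ at every point of $S_G$. Each raises degrees by at most $N\epsilon_rp$. Applying fewer than $k$ of them to $H_\alpha$, we obtain a polynomial $P_{r+1}$ whose least order along $\cY$ on $S_G$ is exactly $1$. Multiplying $G$ by a suitable Jacobian minor of $P_1,\dots,P_{r+1}$ now contradicts the maximality of $r$.

\medskip\noindent\textit{Step 2: $|S_G|\ge cp^k\deg\cY$, where $c>0$ depends only on $N$ and $\delta$.}
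General affine linear forms $y_1,\dots,y_k$ cut $\cY$ in $\deg\cY$ simple zeros of the system $(P,y)$. The remark gives polynomials of degree at most $\delta p/2$ which separate these points. Their products with the monomials in $y$ of degree at most $\delta p/2$ are linearly independent on $\cY$, as one sees from the lowest terms at these points. By Step 1 they are independent on $S_G$.

\medskip\noindent\textit{Step 3: finding $Y$.}
The constants in this step depend only on $N$ and $\delta$. A random rational flat $L$ of codimension $k-1$ contains on average at least $cp\deg\cY$ points of $S_G$. It is transversal to $\cY$ at all but a proportion $O(1/p)$ of these incidences. Call a component $C_0$ of $\cY\cap L$ \textit{rich} if it has at least $\frac12cp\deg C_0$ transversal points in $S_G$. The other components carry at most $\frac12cp\deg\cY$ such points. Hence there is an $a\in S_G$ such that, for a third of the flats $L$ through $a$, a rich curve $C_L$ passes through $a$.

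The union of these curves contains a subset $S'$ of $S_G$ of size at least $c_1p^k$, and $\deg C_L\le D$ by Lemma~\ref{lem:curve}. A polynomial of degree $e$ whose order along $\cY$ at $a$ exceeds $De$ therefore vanishes on $S'$. Choose $e$ with $\binom{e+k+1}{k+1}>\binom{De+k}k$. Then any $k+1$ coordinates satisfy a relation of degree at most $e$ on $S'$. So $S'$ lies on a variety of bounded degree and dimension at most $k$, and some component $Y$ of it contains $c_2p^k$ points of $S'$. This $Y$ has dimension $k$, and the $P_j$ vanish on it because $\epsilon_r$ is small.

\medskip\noindent\textit{Step 4: isolating $Y$.}
The ideal of $Y$ has a Gr\"obner basis of bounded degree. So there are polynomials $g_1,\dots,g_r$ in this ideal and $h$ outside it, all of bounded degree, such that each $P$ in the ideal satisfies $hP=\sum a_lg_l$ with $\deg a_l\le\deg P+O(1)$. Write $hP_j=\sum a_{jl}g_l$. Then $G'=h\det(a_{jl})$ vanishes on $S_G\setminus Y$. It does not vanish identically on $Y$, since the $dP_j$ are independent. It thus has only $O(\epsilon_rp^k)$ rational zeros on $Y$, and $GG'$ is the required polynomial.
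\end{proof}

For large $p$ the variety $Y$ is defined over $\F_p$, because it has so many rational points.

\section{Dimension of the pieces}\label{sec:dim}

We now adopt the conventions at the end of Section~\ref{sec:prelim}. The following recurrence lemma is related to Tao's algebraic regularity lemma (\cite{Tao}), but allows sparse relations.

\begin{lemma}\label{lem:rec}
Let $Y$ and $R$ be geometrically irreducible, with $R$ normal, and let $\varphi_1,\varphi_2:R\to Y$ have a common section. Define $P$ on $L^2(Y)$ by letting $\langle f,Pf'\rangle$ be the limiting average of $f(\varphi_1r)f'(\varphi_2r)$ over $R$. Then $P$ is an orthogonal projection which fixes the constants.

After shrinking $Y$, the closure $L\subseteq Y\times Y$ of the equivalence relation generated by $R$ is geometrically irreducible. If $L=Y\times Y$, then the range of $P$ is spanned by finitely many Frobenian functions.
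\end{lemma}
\begin{proof}
The generic fibre of $\varphi_j$ is normal, connected and has a rational point, so it is geometrically irreducible. Shrink $Y$, and $R$ accordingly, so that both maps are flat with normal, geometrically irreducible fibres. A word $w$ in $P$ and $P^*$ is then the operator defined by an iterated fibre product $R_w\to Y\times Y$, and $R_w$ is normal and geometrically irreducible.

Let $L_w$ be the normalization of the closure of the image of $R_w$ in the algebraic closure of its function field inside $F(R_w)$. The morphism $R_w\to L_w$ has geometrically irreducible generic fibre, so $L_w$ defines the same operator as $R_w$. Choose $w$ with $\dim L_w$ maximal and, subject to this, with $L_w$ of least degree over its image.

If $w$ is a subsequence of $w'$, the section gives a morphism $R_w\to R_{w'}$ over $Y\times Y$. The images have the same closure, which is therefore $L$. So $R_w\to L_{w'}$ is dominant, and $F(L_{w'})\subseteq F(L_w)$. By minimality these fields are equal. All such words $w'$ thus give one operator $P_0$. In particular $(P^*P)^j=P_0$ for all large $j$, so $P^*P=P_0$ is a projection. Then $P=PP^*P=PP_0=P_0$.

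If $L=Y\times Y$, then $P$ has a bounded kernel $\kappa(y,y')$, namely the number of rational points of $L_w$ over $(y,y')$. By Bessel's inequality $P$ has finite rank. The equality $L_{ww}=L_w$ shows that almost all of the Frobenian functions $\kappa(\cdot,y')$ are fixed by $P$. A function orthogonal to all of these is killed by $P$, so they span the range.
\end{proof}

The next proposition is the central step. Log canonical centres were used to produce geometrically irreducible subvarieties in~\cite{Kollar}.

\begin{proposition}\label{prop:dim}
Let $\Gamma\subseteq\F_p^N$ have properties (a) and (b) of Theorem~\ref{thm:section}. Suppose that $\deg G\le p/10$ and that $\Gamma_G$ is a subset of positive density of a geometrically irreducible variety $Y$ of dimension $k$. Then $k\ge n$.
\end{proposition}
\begin{proof}
By (a) we have $k\ge1$. Let $U=\{h\ne0\}$ be a smooth open subset of $Y$ on which $Y$ is cut out by $g_1,\dots,g_{N-k}$. We shall shrink $U$ when needed. On $U^3\times\A^1$, with coordinates $(X_1,X_2,X_3,\lambda)$, let $\fd$ be the ideal generated by the $N$ coordinates of
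\[
\lambda X_1+(1-\lambda)X_2-X_3 .
\]
Let $\fI$ be the ideal of $\Delta\times\A^1$, where $\Delta$ is the diagonal of $U^3$, and let $\beta$ be the log canonical threshold of $\fd$ at the generic point of $\Delta\times\A^1$.

\medskip\noindent\textit{Step 1: the minimal log canonical centre is $\Delta\times\A^1$.}
By Theorem~\ref{thm:centre} this centre is defined over $F$ and is normal at the generic point of $\Delta\times\A^1$. Suppose it is larger. Fixing a general $\lambda\in F$, we get a normal, geometrically irreducible variety $R$ of dimension greater than $k$, on which $\fd$ vanishes and which contains an open part of $\Delta$. Apply Lemma~\ref{lem:rec} to the projections $X_1,X_2$ and to $f=1_{\Gamma_G}$. Since $\langle f,Pf\rangle\ge\langle f,1\rangle^2>0$, there are at least $cp^{k+1}$ pairs $(v,v')\in\Gamma^2$ with $\lambda v+(1-\lambda)v'\in Y$. This contradicts (b).

So there is a divisor computing $\beta$ along which $\fI$ vanishes. Fix an integer $m\ge10N\beta$. The threshold of $\fd^m\fI$ is strictly less than $\beta/m$. By Theorem~\ref{thm:HY} there are a constant $\beta'<\beta$ and, for large $p$, an integer $e\le\beta'p/m$ such that
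\begin{equation}\label{eq:kill}
\fd^{me}\,\fI^{e}\subseteq\fI^{[p]} .
\end{equation}
Note that $Ne\le p/10$.

\medskip\noindent\textit{Step 2: low powers of $\lambda$ occur.}
Work in characteristic $p$, and let $\nu=(\beta+o(1))p$ be maximal with $\fd^\nu\not\subseteq\fI^{[p]}$. At the generic point of $\Delta\times\A^1$, the ideal $\fI$ is generated by parameters $\ell_1,\dots,\ell_k,y_1,\dots,y_k$, where the $\ell_j$ are among the generators of $\fd$ and $\fd\subseteq(\ell)+(y)^2$. Hence $\nu\le\frac32k(p-1)$.

Take a monomial of degree $\nu$ in the generators of $\fd$ which is nonzero modulo $\fI^{[p]}$. Write the generators as the coordinates of $\mu_1X_1+\mu_2X_2+\mu_3X_3$, where $\mu_1+\mu_2+\mu_3=0$. Modulo $\fI^{[p]}$ the monomial becomes a nonzero binary form of degree $\nu$ in $\mu$, and it is invariant under simultaneous permutations of the $X_j$ and the $\mu_j$. If it is divisible by $\mu_1^j$, it is divisible by $(\mu_1\mu_2\mu_3)^j$. Therefore $j\le\nu/3<kp/2$.

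Now substitute $\lambda=\sigma^2$ and $X_1=a$, and put $J=\fm_{(a,a)}+(\sigma^k)$. The quotient by $\fI^{[p]}$ is locally free over the first factor $U$. So we have shown that $\fd^\nu\not\subseteq J^{[p]}$ for general $a\in U(\overline{\F}_p)$. Apply Theorem~\ref{thm:HY} to this family, with $a$ as a parameter in the base. Its limiting threshold is at least $\beta$. Hence, after shrinking $U$ over $F$, we have $\fd^{me}\not\subseteq J^{[p]}$ for \textit{every} $a\in U(\overline{\F}_p)$.

Choose $a\in\Gamma_G\cap U$. We obtain a monomial $\sum_j\lambda^j\Phi_j(X_1,X_2,X_3)$ of degree $me$ in the generators of $\fd$, and an index $j<kp/2$, such that on $U\times U$
\[
\Phi_j(a,\cdot,\cdot)\notin\fm_{(a,a)}^{[p]},\qquad
\fm_{(b,b)}^e\,\Phi_j(b,\cdot,\cdot)\subseteq\fm_{(b,b)}^{[p]}\quad\text{for all }b\in U .
\]
The second statement follows from~\eqref{eq:kill}. The polynomial $\Phi_j$ has degree at most $j$ in $X_1$ and total degree $O(p)$.

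\medskip\noindent\textit{Step 3: separating $a$ from the other rational points.}
Let $\delta_a=\prod_l(1-(x_l-a_l)^{p-1})$, and put
\[
\Psi(x,x')=\Phi_j(x^p,x,x')\,\delta_a(x)^e\,H(x,x').
\]
If $b$ is rational, then $x^p\equiv b$ modulo $\fm_{(b,b)}^{[p]}$. So $\Psi$ vanishes modulo this ideal on $U\times U$ when $b\in U(\F_p)$ and $b\ne a$. We choose $H$, of degree $O(p)$, so that $\Psi$ generates the socle of the quotient when $b=a$.

Let $\theta(b)$ be the coefficient of $\prod_l(x_l-b_l)^{p-1}(x'_l-b_l)^{p-1}$ in the expansion of $\Psi\prod_l(g_l(x)g_l(x'))^{p-1}$. Then $\theta(a)\ne0$, and $\theta$ vanishes on the rest of $U(\F_p)$. This coefficient is the value of a Hasse derivative which is a polynomial in the $p$-th powers of the variables. On rational points $\theta$ therefore agrees with a polynomial of degree at most
\[
\frac{\deg\Psi}{p}+O(1)\le j+Ne+O(1).
\]
The polynomial $Gh\theta$ has degree at most $kp/2+p/5+O(1)$ and is nonzero at exactly one point of $\Gamma$. By (a), $k\ge n$.
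\end{proof}

\begin{theorem}\label{thm:alg}\leavevmode
\begin{enumerate}
\item Each $\Gamma_{i,x}$ is contained in a finite union of geometrically irreducible varieties of dimension $n$, in each of which it has positive density.
\item The same holds for $X$, with varieties of dimension $2n$.
\item Almost all $E_t$ lie on finitely many geometrically irreducible $n$-dimensional subvarieties of the Grassmannian, in each of which they have positive density. The same holds for the $T_t$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Let $G_0$ have degree at most $p/20$ and not vanish on all of $\Gamma$. Theorem~\ref{thm:isolate} with $\epsilon=1/20$ and Proposition~\ref{prop:dim} show that $\Gamma_{G_0}$ has at least $s/C$ points on an irreducible variety of degree at most $C$. Its dimension is $n$, since $|\Gamma|=s$. Repeat this with a $G_0$ of bounded degree which vanishes on the varieties already found. After at most $C$ rounds no point remains.

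(2) Suppose that $\deg G_0\le p/20$ and that $G_0$ is not identically zero on some $E_t$. Then it is nonzero on at least half of $E_t$. Fixing $i\ne t$ and applying the argument of (1) to the sections $\Gamma_{i,x}$, we get $|X_{G_0}|\ge s^2/3C$. Hence the varieties which Theorem~\ref{thm:isolate} produces from $X$, with $\epsilon=1/40$, have dimension $2n$. We conclude as before.

(3) An $n$-space $E\notin\cO$ contains at most $2s/p$ vectors of $X$. Indeed, if $0\ne v\in E\cap E_t$, then a $2$-space through $v$ which is not in $E_t$ contains at most one further $1$-space of $X$.

Every $E_t$ lies in one of the varieties $Y$ of (2). Let $Z$ be a geometrically irreducible family of $n$-spaces in $Y$ with $\dim Z>n$. By Noetherian induction it suffices to find a dense open subset of $Z$ containing only $o(s)$ of the $E_t$. This is clear if the members of $Z$ do not sweep out $Y$. Otherwise take the open set of those $E$ at whose general point the incidence variety is smooth over $Y$. If it contains $cs$ of the $E_t$, then $cs^2/2$ vectors of $X$ each lie on at least $p^{\dim Z-n}/2$ rational members of $Z$. A positive proportion of the members of $Z$ then meet $X$ in a set of positive density. These all belong to $\cO$, which is impossible as $\dim Z>n$. For the $T_t$ use Theorem~\ref{thm:dual}.
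\end{proof}

\section{Finding the tangent spaces}\label{sec:tangent}

Fix $\Gamma=\Gamma_{i,x}$, and let $\cY\subset\cA$ be the union of the varieties in Theorem~\ref{thm:alg}(1). So far $\Gamma$ could be an arbitrary dense subset of each of them.

\begin{proposition}\label{prop:tame}
The indicator of $\Gamma$ agrees almost everywhere on $\cY$ with a Frobenian function $\rho$.
\end{proposition}
\begin{proof}
Let $Y$ be a component of $\cY$, and let $Z$ be one of the varieties of tangent spaces in Theorem~\ref{thm:alg}(3). For $u$ in a dense open part of $Z$, write $T_u$ as the kernel of a linear map $z_u:V\to\A^n$ depending algebraically on $u$. A rational tangent space of $Y$ meets only $o(s)$ members of the spread of $T_i$ nontrivially. So $z_u$ is generically finite on $Y$ for general $u$, and
\[
Z\times Y\times\mathbb{G}_m\to Z\times\A^n,\qquad(u,y,\sigma)\mapsto(u,\sigma^{-2}z_u(y))
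\]
is dominant. On dense open sets it factors as a smooth map with geometrically irreducible fibres onto a variety $B$, followed by a finite map. Let $R$ be the fibre square over $B$, with its two maps to $Y$. The diagonal, with $\sigma=1$ and a fixed general $u$, is a common section. Let $P_{Y,Z}$ and $L$ be as in Lemma~\ref{lem:rec}.

We claim that $L=Y\times Y$. Otherwise take a general rational point $(y_0,y)$ of $L$. The fibre $L_{y_0}$ is smooth at $y$ and has dimension less than $n$. For all $u$ in a dense open subset of $Z$, it contains the projection of the curve through $(u,y,1)$ which is contracted in $B$. This curve has a tangent vector $\tau$ with $z_u(\tau)=z_u(y)$, so $y-\tau\in T_u$. The affine tangent space of $L_{y_0}$ at $y$ thus meets a positive proportion of the tangent spaces of $\cO$. But it has at most $s/p$ points, each on at most two tangent spaces. This proves the claim.

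On each $Y$ let $\rho$ be the orthogonal projection of $1_\Gamma$ onto the sum of the ranges of the $P_{Y,Z}$. It is Frobenian. Put $f=1_\Gamma-\rho$, and let $f_u(z)$ be the sum of $f$ over the fibre $\pi_u=z$. Since $\langle f,P_{Y,Z}f\rangle=0$, the average of $f$ on almost every fibre over $B$ is $o(1)$. Hence
\[
\sum_{u\ne i}\sum_z\Big|\frac1{p-1}\sum_{\sigma\ne0}f_u(\sigma^2z)\Big|=o(s^2).
\]
By Theorem~\ref{thm:section}(c), the left side of
\[
\sum_{u\ne i}\sum_zf_u(z)\big(1+K_{iu}(x,z)\big)=s\sum_{y\in\Gamma}f(y)+(s-1)\sum_{y\in\cY}f(y)
\]
is then $o(s^2)$. The identity holds because the spaces $T_i\cap T_u$ and $E_i$ form a spread, and $\Gamma$ meets each coset of $E_i$ in $\cA$ once. As $f$ is orthogonal to the constants and to $\rho$, we get $\|f\|^2=\langle f,1_\Gamma\rangle=0$.
\end{proof}

We can now compute the signs of Lemma~\ref{lem:gauss} by stationary phase.

\begin{theorem}\label{thm:hess}
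For almost all $t$, the tangent space of $\cY$ at $v_t$ is $T_i\cap T_t$. For almost all pairs $(t,c)$ with $c\in T_t^\perp$, the quadratic term $H$ of $c|_\cY$ at $v_t$ is nondegenerate, and $\omega(c,x)=\chi(\disc H)$.
\end{theorem}
\begin{proof}
The dual variety of each component of $\cY$ is a hypersurface. Otherwise its conormal variety would be fibred by linear contact loci of positive dimension. Then $\Gamma$ would have positive density in one of them, and would contain three collinear points.

Let $U\subseteq\cY$ be a smooth dense open set on which $\rho=\sum a_\alpha\tr\cL_\alpha$, where the $\cL_\alpha$ are lisse $\ell$-adic sheaves with finite monodromy, tame for large $p$. Choose an origin in $\cA$, and let $\cN$ be the variety of pairs $(y,c)\in U\times T_i^*$ with $c$ critical on $U$ at $y$. The projection $\cN\to T_i^*$ is generically finite on each component.

Take a normal crossings compactification of $U$ which maps to the projective closure of $\cA$. By biduality, distinct irreducible varieties have distinct duals. So for $(y,c)$ in a dense open subset of $\cN$, the hyperplane $c=c(y)$ is transversal to all boundary strata and touches $U$ only at $y$, with nondegenerate quadratic term $H$.

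For almost all $(y,c)$, the form $c$ vanishes on $T_i\cap T_u$ for a unique $u\ne i$. By Lemma~\ref{lem:gauss}, the values of $c$ on $\Gamma$ are distributed like those of $Q+c(v_u)$ on $\F_p^n$, where $Q$ is a nondegenerate quadratic form and $\chi(\disc Q)$ is the sign $\omega$ of the extension of $c$ to $T_u^\perp$. Consider the formal combination of complexes on $\A^1$
\[
\mathcal M=\sum_\alpha a_\alpha\, Rc_!\cL_\alpha-R(Q+c(v_u))_!\overline{\mathbb{Q}}_\ell ,
\]
with trace function $h$ of mean $\bar h$. By Proposition~\ref{prop:tame} and Parseval, for almost all $(y,c)$,
\begin{equation}\label{eq:small}
\sum_{a\in\F_p}|h(a)-\bar h|^2=o(p^n).
\end{equation}
Fix a Frobenius element in the local Galois group at the point $c(y)$, and let $\Theta$ denote its trace on vanishing cycles. We compute $\Theta(\mathcal M)$ in two ways.

By transversality and tameness, only the nondegenerate critical points contribute. The Picard--Lefschetz formula (\cite[XIII, XV]{SGA7}) gives
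\[
\Theta(\mathcal M)=\kappa\,\big(\rho(y)\chi(\disc H)-[c(y)=c(v_u)]\,\chi(\disc Q)\big),\qquad|\kappa|=p^{\lfloor n/2\rfloor},
\]
where the bracket is $1$ if the equality holds and $0$ otherwise. On the vanishing cycles of each term, all Frobenius eigenvalues have modulus $|\kappa|$, and inertia acts by the $n$-th power of the quadratic character.

Next decompose $\mathcal M$ into simple perverse sheaves. Their number and conductors are bounded (\cite{SFFK}). The geometrically constant ones add a constant to $h$ and nothing to $\Theta$. Those which are not geometrically simple add nothing to either. The others are constant twists of pairwise geometrically non-isomorphic sheaves $\cG_j$, pure of weight $0$, so that
\[
h=\text{const}+\sum m_j\tr\cG_j,\qquad\Theta(\mathcal M)=\sum m_j\Theta(\cG_j).
\]
By~\cite{Deligne}, the functions $\tr\cG_j$ and the constant $p^{-1/2}$ are orthonormal on $\F_p$ up to $o(1)$. So~\eqref{eq:small} gives $m_j=o(p^{n/2})$. The Frobenius eigenvalues on the vanishing cycles of $\cG_j$ have a common modulus. By~\cite[1.8.4]{Deligne} it is $1$ for $n$ even and $p^{-1/2}$ for $n$ odd. Hence $\Theta(\mathcal M)=o(|\kappa|)$.

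For almost all $(y,c)$ with $y\in\Gamma$ we have $\rho(y)=1$. Comparing the two computations gives $c(y)=c(v_u)$ and $\chi(\disc H)=\chi(\disc Q)$.

It remains to show that $y=v_u$. For fixed $u$, let $\cN_u$ be the part of $\cN$ where $c$ vanishes on $T_i\cap T_u$ and $\cN\to T_i^*$ is \'etale. The components of $\cN_u$ on which $c(y-v_u)$ is not identically zero contain only $O(s/p)$ zeros of this function. So almost all of our pairs lie on components where it vanishes identically. Differentiating, and using $c(dy)=0$, we find $y-v_u\in T_u$. As $X\cap T_u=E_u$, this means $y=v_u$. Thus, for almost all $t$, almost every form which is critical at $v_t$ vanishes on $T_i\cap T_t$. Both statements follow.
\end{proof}

\section{Finding the field}\label{sec:field}

Theorem~\ref{thm:hess} holds for every choice of $i$ and $x$, so its conclusions hold for almost all $(i,x,t,c)$.

\begin{lemma}\label{lem:forms}
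There are nonconstant forms $e_i$ on $V/T_i$ and $d_t$ on $E_t$, of degree at most $n$, such that $e_i\circ M_{it}$ is proportional to $d_t$ for almost all $(i,t)$.
\end{lemma}
\begin{proof}
Let $Z$ be one of the varieties of $n$-spaces in Theorem~\ref{thm:alg}(3). A tangent vector $\tau$ of $Z$ at $E_t$ is a linear map $E_t\to V/E_t$. The map $E\mapsto E\cap\cA$ is injective on a subset of $Z$ of positive density, so it is generically \'etale onto a component of $\cY$. By Theorem~\ref{thm:hess}, for almost all $t$ and $v\in E_t$, the map $\tau\mapsto\tau v$ is an isomorphism onto $T_t/E_t$. In particular $T_t$ is given by a rational map on $Z$. Let $b_t(v)$ be the determinant of $\tau\mapsto\tau v$, a nonzero form of degree $n$ on $E_t$.

Differentiating $T_t^\perp$ along $\tau$ assigns to $c\in T_t^\perp$ a form $\tau c\in(T_t/E_t)^*$. Extend $c$ and $v$ to local sections over $Z$ and differentiate the identity $c(\partial_{\tau'}v)=0$. This shows that the Hessian of $c|_\cY$ at $v$ is
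\[
(\tau,\tau')\mapsto-(\tau c)(\tau'v).
\]
Its determinant therefore factors. So there are forms $a_t$ on $T_t^\perp$ with
\[
\omega(c,x)=\chi(a_t(c))\,\chi(b_t(M_{it}^{-1}x))
\]
for almost all $(i,x,t,c)$. By~\eqref{eq:K} and Parseval there are functions $\eta_t$ on $V/T_t$, not depending on $i$, such that for almost all $(i,t)$
\[
\chi(b_t(M_{it}^{-1}x))\,\eta_t(z)\approx K_{it}(x,z)=K_{ti}(z,x)\approx\eta_i(x)\,\chi(b_i(M_{ti}^{-1}z)),
\]
with mean square error $o(1)$. Since $K_{it}=\pm1$, the function $\chi\circ b_t\circ M_{it}^{-1}$ is proportional to $\eta_i$ up to such an error. It has mean $o(1)$, because $\sum_xK_{it}(x,z)=0$ for $z\ne0$.

By Lang--Weil, for almost all $(i,t,t')$ the product of $b_t\circ M_{it}^{-1}$ and $b_{t'}\circ M_{it'}^{-1}$ is a constant times a square, while neither factor is. Let $d_t$ be the product of the irreducible factors of odd multiplicity in $b_t$, and let $e_i=d_{t'}\circ M_{it'}^{-1}$ for a typical $t'$.
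\end{proof}

\begin{lemma}\label{lem:semilinear}
The spaces $V/T_i$ and $E_t$ can be identified with $\F_s$ so that, for almost all $(i,t)$, the map $M_{it}$ has the form $v\mapsto av^\sigma$ with $\sigma\in\mathrm{Aut}(\F_s)$.
\end{lemma}
\begin{proof}
Take $i\ne j$ for which Lemma~\ref{lem:forms} holds for almost all $t$. Let $G_i\le\mathrm{GL}(V/T_i)$ be the group preserving $e_i$ up to a scalar. Almost all of the maps $C_t=M_{jt}M_{it}^{-1}$ lie in one coset of $G_i$. For every $x\ne0$, the map $t\mapsto C_tx$ is at most two-to-one by Theorem~\ref{thm:section}(c). So every orbit of $G_i$ on nonzero vectors has size at least $s/2-o(s)$. Since $e_i$ has at most $ns/p$ zeros, it has no nontrivial zero.

An element of order $p$ in $G_i$ would be $\exp N$ with $N\ne0$ nilpotent, and would fix $e_i$. Choose $v$ and $l\ge1$ with $N^lv\ne0=N^{l+1}v$. The polynomial $e_i(\exp(\lambda N)v)$ has degree less than $p$ and is constant on $\F_p$. Its top coefficient gives $e_i(N^lv)=0$, a contradiction.

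So $p\nmid|G_i|$, and by Jordan's theorem $G_i$ has an abelian subgroup of index bounded in terms of $n$. Any subgroup of bounded index has all its nonzero orbits larger than $s/p$, and is therefore irreducible. Hence this abelian subgroup spans a field of order $s$. The field does not depend on the subgroup, as one sees by intersecting two of them. It is thus determined by $e_i$ up to scalars. In the same way $d_t$ determines a field acting on $E_t$, and $M_{it}$ carries one field to the other.
\end{proof}

\begin{theorem}\label{thm:main}
For every $n$ there is a number $p_0(n)$ such that, for every prime $p\ge p_0(n)$, every pseudo-oval of order $p^n$ is a pseudo-conic.
\end{theorem}
\begin{proof}
Choose three indices, say $1,2,3$, for which Lemma~\ref{lem:semilinear} holds for almost all $t$. The map $(\pi_1,\pi_2,\pi_3)$ identifies $V$ with $\F_s^3$, and for almost all $t$
\[
E_t=\{(av,\,bv^\sigma,\,cv^\tau):v\in\F_s\},
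\]
where $a,b,c\neq 0$ and $\sigma,\tau$ depend on $t$. After twisting the coordinates by automorphisms, we have $\sigma=\tau=1$ for a positive proportion of the $t$.

Take $u\notin\{1,2,3\}$ for which the lemma also holds for almost all $t$, and write
\[
\pi_u(x_1,x_2,x_3)=\sum_{k=0}^{n-1}\ell_k(x_1,x_2,x_3)^{p^k}
\]
with $\F_s$-linear forms $\ell_k$. There are three elements $E_t$ with $\sigma=\tau=1$ on which $\pi_u$ is a monomial with one and the same exponent. They span $V$, so all but one of the $\ell_k$ vanish. Hence almost all $T_u$ are $\F_s$-subspaces.

Fix such a $u$, with equation $\alpha_1x_1+\alpha_2x_2+\alpha_3x_3=0$. The $\alpha_j$ are nonzero, since three tangent spaces meet trivially. For almost all $t$ the map $\alpha_1av+\alpha_2bv^\sigma+\alpha_3cv^\tau$ is a monomial. Unless $\sigma=\tau=1$, two of its terms must cancel. This determines one of the maps $M_{jt}M_{it}^{-1}$ with $i,j\in\{1,2,3\}$, so it happens for at most six values of $t$. Hence almost all $E_t$ are points of $\pg(2,s)$.

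Finally let $Y$ be one of the varieties of Theorem~\ref{thm:alg}(2). It is swept out by a family $Z$, and by the proof of Lemma~\ref{lem:forms} its tangent space at almost every vector of $X\cap Y$ is the corresponding $T_t$. Extend the inclusion $V=\F_s^3\subset\overline{\F}_p^{\,3}$ to a linear map on $V\otimes\overline{\F}_p$. On these tangent spaces it has rank $2$. So it maps $Y$ into the cone over an irreducible plane curve of bounded degree. This curve is not a line, because it contains three of the points $E_t$.

Every vector of $X$ therefore lies over a plane curve of bounded degree without linear components. If some $E_t$ contained two vectors independent over $\F_s$, their $\F_p$-span would give $p+1$ collinear points on this curve, which is impossible. So every $E_t$ is a point of $\pg(2,s)$. Thus $\cO$ is elementary, and it is a pseudo-conic by Segre's theorem.
\end{proof}

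The theorem includes the pseudo-ovals of $\pg(3m-1,q)$ with $q^m=p^n$. The scalars of $\F_q$ fix every element of $\cO$, so they form a subfield of the field $\F_s$ found above.

\section{Implications of our results}\label{sec:impl}

In the first three subsections, $p\ge p_0(n)$ is prime and $s=p^n$.

\subsection{Translation generalized quadrangles and eggs}
Every translation generalized quadrangle of order $(s,s)$ is isomorphic to $T(\cO)$ for a pseudo-oval $\cO$, and a pseudo-conic gives the parabolic quadric (\cite[8.7.1, 3.2.2]{PT}).

\begin{corollary}
A translation generalized quadrangle of order $(s,s)$ is isomorphic to $Q(4,s)$.
\end{corollary}

The next statement needs no assumption that the egg is good.

\begin{corollary}
If $s+1$ elements of an egg of $\pg(4n-1,p)$ lie in a subspace $\pg(3n-1,p)$, then they form a pseudo-conic.
\end{corollary}

\subsection{Laguerre planes}
Finite elation Laguerre planes are exactly those constructed from dual pseudo-ovals (\cite{Steinke}), and pseudo-conics give the Miquelian planes.

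\begin{corollary}
An elation Laguerre plane of order $s$ is Miquelian.
\end{corollary}

\subsection{Additive MDS codes}
The coordinate maps of an additive code over $\F_s$ with $s^3$ words, length $s+1$ and minimum distance $s-1$ define a pseudo-oval in the dual space of the code (\cite{BGL}).

\begin{corollary}
Every such code is equivalent, under additive bijections of the coordinates, to an extended Reed--Solomon code.
\end{corollary}

\subsection{Planar functions}
Let $\Gamma$ be the graph of a planar function on $\F_p^n$. Its nontrivial character sums are $0$ or $\pm\zeta^ag^n$, so Theorem~\ref{thm:section}(a) holds for $\Gamma$. Let $r_\lambda$ count the fibres of the map in Theorem~\ref{thm:section}(b). The Galois action on the character sums gives $r_\lambda-1=\pm(r_{1/2}-1)$, and $r_{1/2}\le2$ by planarity. So (b) holds too, and the proof of Theorem~\ref{thm:alg}(1) applies.

\begin{corollary}
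The graph of a planar function on $\F_p^n$ lies on an $n$-dimensional variety whose degree is bounded in terms of $n$ alone.
\end{corollary}

\end{document}
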